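\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{THM}{Theorem}
\newtheorem{LEM}{Lemma}[section]
\newtheorem{PRP}[LEM]{Proposition}
\numberwithin{equation}{section}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\mT}{\mathcal{T}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mB}{\mathcal{B}}
\newcommand{\vep}{\varepsilon}

\title{On the critical point of spread-out lattice trees\\ and lattice animals in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the rate, with its constant, at which the critical point of range-$L$ lattice trees and lattice animals on $\Z^d$ approaches the mean-field value $1/e$, for every $d\ge1$. This was previously known for $d>8$. The gap has order $L^{-4d/(8-d)}$ for $d\le3$, $L^{-4}\log L$ for $d=4$, and $L^{-d}$ for $d\ge5$. For $d\le3$ the constant is the free energy of a self-repelling version of integrated super-Brownian excursion. In the plane we evaluate it in terms of the first zero of the Airy function. The upper bound uses a modulus of continuity for ancestral paths and a lower bound on the mass near every point of the range.
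\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

Critical branching random walk is the mean-field model for many spread-out lattice systems, among them percolation, the contact process, lattice trees and lattice animals. As the range $L$ grows, the critical point of such a system tends to its mean-field value, and the gap between the two measures the cost of self-interaction. Above the upper critical dimension the gap has been computed by the lace expansion (\cite{HS05}, \cite{KS24}). In lower dimensions other methods are needed; for percolation with $d=2,3$ the order of the gap was found in \cite{FP16} and \cite{Hong}.

Lattice trees and lattice animals have upper critical dimension $8$. Penrose \cite{Pen94} showed in 1994 that the critical point is $1/e+O(L^{-2d/7}\log L)$ (see also \cite{MS11}). Kawamoto and Sakai \cite{KS24} improved this to $1/e+CL^{-d}+O(L^{-d-1})$, with explicit $C$, when $d>8$. To our knowledge Penrose's estimate has remained the best one for $d\le8$, where even the order of the gap was unknown. We obtain the exact leading asymptotics for both models in all dimensions.

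\subsubsection*{{\em Lattice trees and lattice animals}}

Let $\|\cdot\|$ be the $L_\infty$ norm and let $o$ be the origin. Sites $x,y\in\Z^d$ are joined by a bond if $0<\|x-y\|\le L$, so each site has $V=(2L+1)^d-1$ neighbours. A \emph{lattice animal} is a finite connected subgraph of this graph, and a \emph{lattice tree} is an animal with no cycle. Most arguments apply to both models, and we use the word \emph{polymer} for an object of the model under consideration.

The \emph{weight} of a set of $k$ bonds is $(z/V)^k$. Let $g_n$ be the number of polymers that contain $o$ and have $n-1$ bonds. The critical point $z_c$ is the radius of convergence of $\sum_ng_n(z/V)^{n-1}$, so that $V/z_c$ is the growth constant. We write
\[
z=e^{\lambda-1},\qquad z_c=e^{\lambda_c-1}.
\]

Let $D$ be the uniform distribution on the neighbours of $o$, and let $\sigma^2\sim L^2/3$ be the variance of one coordinate; note that $L\le2\sigma$. Let $U$ be the uniform density on $[-1,1]^d$. Throughout, $L$ is large, and $c,C$ are positive constants depending only on $d$ unless a subscript says otherwise.

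The function $V\hat D+1$ is a product of Dirichlet kernels. This gives the standard estimates
\begin{equation}\label{fourier}
1-|\hat D(k)|\ge c\,(L^2|k|^2\wedge1)\ \text{ on }[-\pi,\pi]^d,\qquad \int_{[-\pi,\pi]^d}|\hat D(k)|\,dk\le C\frac{(\log L)^d}{V},
\end{equation}
and, by Fourier inversion,
\begin{equation}\label{heat}
\sup_xD^{*j}(x)\le CV^{-1}j^{-d/2}\quad(j\ge1).
\end{equation}
Moreover $L^dD^{*j}(o)\to U^{*j}(o)$ for fixed $j\ge2$, and $(2\pi\sigma^2j)^{d/2}D^{*j}(o)\to1$ as $j,L\to\infty$.

\subsubsection*{{\em Branching random walk and unfolding}}

Under $\P$, let $\mT$ be a Galton--Watson tree with Poisson$(1)$ offspring. Embed it in $\Z^d$ by a map $\phi$ which sends the root to $o$ and has independent increments of law $D$ along the edges. We write $|uv|$ for the tree distance and $\bar v$ for the parent of $v$. We have
\[
p_n:=\P(|\mT|=n)=e^{-n}n^{n-1}/n!\sim(2\pi)^{-1/2}n^{-3/2}.
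\]
Under $\P_n=\P(\cdot\mid|\mT|=n)$, the tree is a uniform rooted tree on $n$ labelled vertices. Distinct vertices $u,v$ \emph{collide} if $\phi(u)=\phi(v)$, and $Q$ is the number of colliding pairs.

Fix an ordering of the $V$ possible steps. Explore a polymer $G\ni o$ by depth-first search from $o$, always taking the first unused bond at the current site. If that bond leads to a site already visited, record a leaf at that site and stay put. The result is an embedded rooted tree with one edge for each bond of $G$, which we call the \emph{unfolding} of $G$. It determines $G$. Each recorded leaf collides with one of its own ancestors, because a site from which the search has backtracked has no unused bonds.

Let $\mA$ be the event that $(\mT,\phi)$ is the unfolding of a polymer, and put
\[
Z_n=\P_n(\mA).
\]
For lattice trees $\mA=\{Q=0\}$, as in \cite{BCHS}. The numbers of children that a vertex places on its neighbouring sites are independent Poisson$(1/V)$ variables. Hence each unfolding with $n$ vertices has probability $e^{-n}V^{1-n}$, and
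\begin{equation}\label{un}
u_n:=z\,g_n(z/V)^{n-1}=p_ne^{\lambda n}Z_n.
\end{equation}

We use the following form of Cayley's formula \cite{Moon}. For a fixed forest whose components have $k_1,\dots,k_m$ vertices, the $\P_n$-expected number of injective homomorphisms into $\mT$ is
\begin{equation}\label{cayley}
(n)_{k_1+\dots+k_m}\prod_ik_in^{1-k_i},\qquad\text{where }(n)_k=n(n-1)\cdots(n-k+1).
\end{equation}
In particular
\begin{equation}\label{pairs}
\E_n\#\{(u,v):|uv|=j\}=(j+1)(n)_{j+1}n^{-j}\le n(j+1)e^{-j^2/2n}.
\end{equation}

\subsubsection*{{\em Integrated super-Brownian excursion}}

Let $s_n=\sigma n^{1/4}$ and $\mu_n=n^{-1}\sum_{v}\delta_{\phi(v)/s_n}$. As $n\to\infty$, the $\P_n$-law of $\mu_n$ converges to that of a random probability measure $\mu$ on $\R^d$, the integrated super-Brownian excursion (ISE) \cite{Ald93b}.

This remains true if $L$ grows with $n$, or if the steps are Gaussian. Indeed, the distances between finitely many uniformly sampled vertices, divided by $\sqrt n$, converge to those in the continuum random tree \cite{Ald93a}. Given the tree, the central limit theorem applies to their positions, uniformly in $L$.

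Define
\[
I_K(\nu)=(2\pi)^{-d}\int_{|\xi|\le K}|\hat\nu(\xi)|^2d\xi,\qquad I=\lim_{K\to\infty}I_K(\mu)>0.
\]
The limiting distance between two sampled vertices has density $xe^{-x^2/2}$, so
\[
\E I=\int_0^\infty(2\pi x)^{-d/2}xe^{-x^2/2}\,dx.
\]
This is finite for $d\le3$. In that case $I$ is the integral of the squared density of ISE, that is, its self-intersection local time.

\section{Statement of main results}\label{sec:main}

\subsection{Main results}

Let $\gamma=2-d/4$. For $d\le3$ put
\[
a_d=\liminf_{t\to\infty}\,-\frac1t\log\E\exp\big(-\tfrac12t^\gamma I\big).
\]
For $d\ge5$ put
\[
b_{\rm T}=\frac12\sum_{j\ge2}(j+1)U^{*j}(o),\qquad b_{\rm A}=b_{\rm T}-\frac1{2e}\sum_{j\ge3}U^{*j}(o),
\]
and let $b=b_{\rm T}$ for trees and $b=b_{\rm A}$ for animals. For $d=4$ let $b=9/(4\pi^2)$ in both models.

\begin{THM}[Critical point]\label{thm:crit}
We have $0<a_d<\infty$ for $d\le 3$. For lattice trees and for lattice animals, as $L\to\infty$,
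\[
ez_c-1\sim\begin{cases}
a_d\,(\sqrt3/L)^{4d/(8-d)},&d=1,2,3,\\[2pt]
\dfrac9{4\pi^2}\,\dfrac{\log L}{L^4},&d=4,\\[6pt]
b\,L^{-d},&d\ge5.
\end{cases}
\]
\end{THM}

In the plane the constant can be evaluated. Let $\mB$ be the area under a standard Brownian excursion of length one. Let $-\alpha_1>-\alpha_2>\cdots$ be the zeros of the Airy function, so that $\alpha_1=2.3381\ldots$.

\begin{THM}[Two dimensions]\label{thm:airy}
If $d=2$ then $\pi I$ has the same law as $\mB$, and $a_2=\alpha_1/(2\pi^{2/3})$. Hence for both models
\[
ez_c-1\sim\frac{\alpha_1}2\Big(\frac3\pi\Big)^{2/3}L^{-4/3}=(1.1336\ldots)L^{-4/3}.
\]
\end{THM}

Theorem~\ref{thm:crit} is deduced from a count of polymers on the scale at which self-avoidance is first felt. Define
\[
N=\begin{cases}\sigma^{d/\gamma},&d\le3,\\ L^4/\log L,&d=4,\\ L^d,&d\ge5,\end{cases}
\qquad
Z(t)=\begin{cases}\E\exp(-\frac12t^\gamma I),&d\le3,\\ e^{-bt},&d\ge4.\end{cases}
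\]
The scale $N$ is chosen so that
\begin{equation}\label{scale}
NV^{-1}\sum_{1\le j\le3\sqrt N}j^{1-d/2}\le C.
\end{equation}
The function $Z$ is continuous and decreases from $1$ to $0$. By Jensen's inequality,
\begin{equation}\label{jensen}
Z(t)\ge\exp(-Ct^{7/4})\quad\text{for }t\ge1.
\end{equation}

\begin{THM}[Polymers of size $tN$]\label{thm:cross}
If $L\to\infty$ and $n/N\to t\in[0,\infty)$, then $Z_n\to Z(t)$. Equivalently, $g_n\sim Z(t)\,V^{n-1}n^{n-1}/n!$.
\end{THM}

Since $Z$ is continuous, it follows that $\max_{n\le KN}|Z_n-Z(n/N)|\to0$ for each $K$. With $a=\liminf_{t\to\infty}-t^{-1}\log Z(t)$, Theorem~\ref{thm:crit} says that
\begin{equation}\label{goal}
N\lambda_c\to a\in(0,\infty).
\end{equation}

\subsection{Discussion}

By \eqref{un}, $\lambda_c$ is the exponential rate of decay of $Z_n$ at fixed $L$. So \eqref{goal} asserts that the limits $n\to\infty$ and $L\to\infty$ can be interchanged. An interchange of this kind was proved for weakly interacting linear polymers in one dimension in \cite{HHK03}. Here it requires that we cut and glue polymers of size $tN$ at a cost which is subexponential in $t$ and \emph{bounded in $N$}. The classical concatenation at extreme sites \cite{Klein} loses a power of $N$, which is too much.

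To glue at bounded cost we need of order $N$ sites close to the extreme point of a polymer. Weak convergence to ISE does not give this, because it does not detect thin parts of the range. We use the idea by which Holmes and Perkins \cite{HP20} passed from convergence of measures to convergence of ranges for high-dimensional models. A modulus of continuity for ancestral paths is combined with a lower bound on the progeny of each long-lived ancestor, and this puts macroscopic mass near every point of the range. (Such a modulus goes back to \cite{DIP89}; see \cite{CCFK} for a recent use of lower mass bounds in percolation.) We prove a quantitative version for the free branching random walk. Its failure probability is far smaller than $Z(t)$, so it survives conditioning on self-avoidance, even in low dimensions.

Theorem~\ref{thm:airy} is an instance of dimensional reduction, predicted by Parisi and Sourlas \cite{PS81} and proved for a class of continuum polymers by Brydges and Imbrie \cite{BI03}. Identity \eqref{dimred} below is the Gaussian case of their formula. The Airy function appears in Cardy's non-rigorous treatment of planar branched polymers \cite{Cardy}. Our contribution here is the passage to ISE and to the lattice models, which have no known exact reduction.

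For $d>8$ Theorem~\ref{thm:crit} recovers the constants of \cite{KS24} without the lace expansion, though not their error term. We have no closed form for $a_1$ or $a_3$, and we make no claim about critical exponents at fixed $L$.

Section~\ref{sec:mod} contains the modulus of continuity and the mass bound. Theorem~\ref{thm:cross} is proved in Section~\ref{sec:cross}. Sections~\ref{sec:lower} and \ref{sec:upper} give the two halves of \eqref{goal}, and Section~\ref{sec:airy} proves Theorem~\ref{thm:airy}.

\section{Modulus of continuity and mass near the range}\label{sec:mod}

In this section we work under $\P$. Let $q_j$ be the probability that $\mT$ has height at least $j$. From $q_{j+1}=1-e^{-q_j}\le q_j/(1+q_j/2)$ we get
\begin{equation}\label{surv}
q_j\le2/(j+2).
\end{equation}
Fix $A\ge4$, a power of two $h=2^J\ge\max(A,8)$, and $H\ge h$. The \emph{anchor} of a vertex in generation $g$ is its ancestor in generation $h(\lfloor g/h\rfloor-1)^+$. The next two lemmas are analogues of the chaining and mass estimates in \cite[Sections 3 and 4]{HP20}.

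\begin{LEM}\label{lem:mod}
The probability that some vertex of generation at most $H$ is embedded at distance more than $A\sigma\sqrt h$ from its anchor is at most $CHh^{-2}e^{-cA^2}$.
\end{LEM}

\begin{proof}
For a vertex in generation $g$, put $g_j=2^j(\lfloor g/2^j\rfloor-1)^+$ for $0\le j\le J$. Then $g_0=(g-1)^+$, and $g_J$ is the generation of the anchor. The interval $[g_{j+1},g_j]$ is a union of at most two intervals $[i2^j,(i+1)2^j]$, each with $(i+2)2^j\le g$.

Suppose that the displacement of the ancestral path over each such interval is at most
\[
y_j=\tfrac1{25}A\sigma\sqrt h\,2^{-(J-j)/4}.
\]
Then the distance to the anchor is at most $L+2\sum_{j<J}y_j\le A\sigma\sqrt h$.

So on the event in question there are $j<J$, $i<H2^{-j}$ and a vertex in generation $(i+1)2^j$ which moved more than $y_j$ in its last $2^j$ steps and has a descendant $2^j$ generations later. Each generation has mean size one. By Hoeffding's inequality and \eqref{surv}, the expected number of such vertices is at most
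\[
\sum_{j<J}H2^{-j}\cdot2d\exp\big(-cA^22^{(J-j)/2}\big)\cdot2^{1-j}\le CHh^{-2}e^{-c'A^2}.\qedhere
\]
\end{proof}

\begin{LEM}\label{lem:thin}
The probability that $\mT$ has height at least $h$, but at most $h^2/A$ vertices in generations $0,\dots,h-1$, is at most $Ch^{-1}e^{-cA}$.
\end{LEM}

\begin{proof}
We use a counting of small generations, as in \cite{KN09}. Let $m=\lceil8h/A\rceil\le9h/A$. Call a generation \emph{small} if it has between $1$ and $m$ vertices. On the event in question, at least $h/4$ of the generations in $[h/2,h)$ are small.

Let $\tau_1$ be the first small generation at or after $h/2$, and let $\tau_{i+1}$ be the first at or after $\tau_i+4m$. Then at least $h/(16m)\ge A/144$ of these stopping times are finite. By \eqref{surv}, $\P(\tau_1<\infty)\le4/h$. Given the past up to a finite $\tau_i$, the probability that $\tau_{i+1}<\infty$ is at most $mq_{4m}\le1/2$. The result follows.
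\end{proof}

\begin{PRP}\label{prop:mass}
Outside an event of probability at most $CHh^{-2}e^{-cA}$, the following holds. If the height of $\mT$ lies in $[h,H]$, then for every $v\in\mT$,
\[
\#\{u\in\mT:\|\phi(u)-\phi(v)\|\le3A\sigma\sqrt h\}\ge h^2/A.
\]
\end{PRP}

\begin{proof}
Exclude the event of Lemma~\ref{lem:mod}. Exclude also the event that, for some vertex in a generation $ih\le H$, the subtree of its descendants is as in Lemma~\ref{lem:thin}. The expected number of such vertices is at most $CHh^{-2}e^{-cA}$.

Let $w$ be the anchor of $v$. It has a descendant $h$ generations later: this is an ancestor of $v$ if $v$ has generation at least $h$, and otherwise $w$ is the root. So $w$ has more than $h^2/A$ descendants $u$ with $|wu|<h$. Each of these has the same anchor as $w$. Hence $\|\phi(u)-\phi(w)\|\le2A\sigma\sqrt h$, while $\|\phi(w)-\phi(v)\|\le A\sigma\sqrt h$.
\end{proof}

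\section{Counting polymers of size $tN$}\label{sec:cross}

In this section we prove Theorem~\ref{thm:cross}. By \eqref{heat} and \eqref{pairs},
\begin{equation}\label{EQ}
\E_nQ\le CnV^{-1}\sum_{j\ge1}j^{1-d/2}e^{-j^2/2n}.
\end{equation}
This is bounded when $n/N$ is bounded, and tends to $0$ when $n/N\to0$. Since $\{Q=0\}\subset\mA$ in both models, the case $t=0$ follows. From now on $n/N\to t>0$, and constants in this section may depend on $t$.

\subsection{Lattice trees with $d\ge4$}\label{sec:high}

Let $J=\lfloor\sqrt n/(\log n)^2\rfloor$. Call a path $P$ in $\mT$ \emph{short} if its length satisfies $1\le|P|\le J$. The terms $j>J$ contribute $o(1)$ to \eqref{EQ}; when $d=4$ they contribute $O(\log\log L/\log L)$. So with high probability only the endpoints of short paths collide.

Let $\chi_P$ be the indicator that the endpoints of $P$ collide, and put
\[
\Lambda=\sum_{P\text{ short}}\E_n[\chi_P\mid\mT]=\sum_{P\text{ short}}D^{*|P|}(o).
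\]
By \eqref{pairs}, $\E_n\Lambda\sim\frac n2\sum_{j\le J}(j+1)D^{*j}(o)$. For $d\ge5$ this tends to $b_{\rm T}t$, by \eqref{heat} and dominated convergence. For $d=4$ it is asymptotic to $\frac n2(2\pi\sigma^2)^{-2}\log J$. As $\log J\sim2\log L$, the limit is $9t/(4\pi^2)$.

Let $P,P'$ be distinct short paths which share a vertex, named so that $P'$ has an edge outside $P$. Condition on $\mT$, and then on the steps along $P$. By \eqref{heat}, both $\E_n[\chi_P\chi_{P'}\mid\mT]$ and $\E_n[\chi_P\mid\mT]\E_n[\chi_{P'}\mid\mT]$ are at most
\[
CV^{-2}|P|^{-2}|P'\setminus P|^{-2}.
\]
Let $\Delta$ be the sum of this bound over all such pairs. The shape of $P\cup P'$ is specified by five lengths: three which sum to $|P|$, and two which sum to $|P'\setminus P|$. By \eqref{cayley}, each shape occurs at most $(2J+1)n$ times on average. Therefore
\begin{equation}\label{Delta}
\E_n\Delta\le CV^{-2}\cdot Jn\cdot J\cdot\log J\to0.
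\end{equation}

Given $\mT$, the variable $\chi_P$ is independent of the family of all $\chi_{P'}$ with $P'$ disjoint from $P$. For indicators with such dependency neighbourhoods, the Chen--Stein theorem \cite[Theorem 1]{AGG} bounds the error in the Poisson approximation by the sum of the products of means, and of the joint means of distinct indicators, over neighbouring pairs. This gives
\begin{equation}\label{CS}
\Big|\P_n\Big(\sum_P\chi_P=0\,\Big|\,\mT\Big)-e^{-\Lambda}\Big|\le C\Delta+\Lambda/V.
\end{equation}
Finally $(n)_{k+k'}\le(n)_k(n)_{k'}$, so by \eqref{cayley} pairs of disjoint paths contribute at most $(\E_n\Lambda)^2$ to $\E_n\Lambda^2$. Hence $\operatorname{Var}\Lambda\le\E_n[C\Delta+\Lambda/V]\to0$. Thus $\Lambda\to bt$ in probability, and $Z_n\to e^{-bt}$.

\subsection{Lattice trees with $d\le3$}\label{sec:low}

Here $n^2s_n^{-d}=n^\gamma\sigma^{-d}\to t^\gamma$, and $n/V$ is of order $n^{d/4-1}$. List the vertices as $v_1,\dots,v_n$, in an order which depends only on $\mT$ and puts parents before children. Define
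\[
c_i=\sum_{j<i}D\big(\phi(v_j)-\phi(\bar v_i)\big)\le n/V,\qquad Y=\sum_{i=2}^nc_i.
\]
Reveal $\mT$ first and then the positions in order. If there has been no collision before step $i$, then $c_i$ is the conditional probability of a collision at step $i$. Also $\E_nY=\E_nQ\le C$.

\begin{LEM}\label{lem:Y}
$\displaystyle\lim_{K\to\infty}\limsup_{L\to\infty}\E_n\big|Y-\tfrac12t^\gamma I_K(\mu_n)\big|=0$.
\end{LEM}

\begin{proof}
Split the list into $m$ consecutive segments $S_1,\dots,S_m$, each of length at most $2n/m$. Treating $|uv|\le\vep\sqrt n$ by \eqref{pairs}, and the other pairs trivially, we get for large $L$
\begin{equation}\label{Theta}
\Theta:=V^{-1}\,\E_n\sum_i\sum_{u,v\in S_i}(1+|uv|)^{-d/2}\le C\big(\vep^{2-d/2}+\vep^{-d/2}/m\big).
\end{equation}
By \eqref{heat}, the terms of $Y$ in which $v_j$ and $v_i$ lie in the same segment have total mean at most $C\Theta$. The remaining terms add up to
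\begin{equation}\label{bilinear}
\sum_{i<i'}(2\pi)^{-d}\int_{[-\pi,\pi]^d}\hat D(k)\,f_i(k)\,\overline{\tilde f_{i'}(k)}\,dk,
\end{equation}
where $f_i(k)=\sum_{u\in S_i}e^{\mathrm ik\cdot\phi(u)}$ and, for $i\ge2$, $\tilde f_i(k)=\sum_{v\in S_i}e^{\mathrm ik\cdot\phi(\bar v)}$.

Given $\mT$, the mean of $e^{\mathrm ik\cdot(\phi(u)-\phi(v))}$ is $\hat D(k)^{|uv|}$, and $|\bar u\bar v|\ge|uv|-2$. So \eqref{pairs} gives
\begin{equation}\label{L2}
\E_n|f_i(k)|^2,\ \E_n|\tilde f_i(k)|^2\le Cn\,(1-|\hat D(k)|)^{-2}.
\end{equation}
By Cauchy--Schwarz and \eqref{fourier}, the part of \eqref{bilinear} with $|k|>K/s_n$ has mean absolute value at most
\[
Cm^2n\Big[L^{-4}(K/s_n)^{d-4}+V^{-1}(\log L)^d\Big]\le Cm^2K^{d-4}+o(1).
\]

On $|k|\le K/s_n$ we have $\hat D(k)=1+o(1)$ and $|\tilde f_i-f_i|=o(n)$, uniformly and deterministically. This region has volume $CK^ds_n^{-d}$ and is symmetric. Its contribution to \eqref{bilinear} is therefore
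\[
\frac12n^2s_n^{-d}I_K(\mu_n)-\frac1{2(2\pi)^d}\sum_i\int_{|k|\le K/s_n}|f_i(k)|^2dk+o(1).
\]
By \eqref{fourier}, $\int_{|k|\le1/L}|\hat D(k)|^jdk\le CV^{-1}(1+j)^{-d/2}$. So the middle term has mean absolute value at most $C\Theta$. Now let $L\to\infty$, $K\to\infty$, $m\to\infty$ and $\vep\to0$, in that order.
\end{proof}

To pass from $Y$ to $\P_n(Q=0)$ we use the sequential sampling of \cite{RR55}, with a cutoff. Fix $M$. Under $\tilde\P_n$, sample $\mT$ as before and place the vertices in order. If $c_2+\dots+c_i\le M$, give $v_i$ a step of law $D$ conditioned to avoid all earlier vertices. Otherwise give it a step of law $D$. Since $c_i\le n/V\to0$, we have $d\tilde\P_n/d\P_n\le e^{2M}$ for large $L$, and
\begin{equation}\label{rosen}
\P_n(Q=0,\,Y\le M)=\tilde\E_n\Big[\prod_i(1-c_i);\,Y\le M\Big]=\tilde\E_n\big[e^{-Y};\,Y\le M\big]+o(1).
\end{equation}

We can realise $\tilde\P_n$ from independent steps of law $D$, by resampling a step whenever it is forbidden. The expected number of resampled steps is at most $M$, and each changes the position of any vertex by at most $2L=o(s_n)$. So $\mu_n$ converges in law to $\mu$ under $\tilde\P_n$ as well.

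Lemma~\ref{lem:Y} holds under $\tilde\P_n$ because the density is bounded. Each $I_K$ is continuous, and $I_K(\mu)\uparrow I<\infty$. Hence $Y$ converges in law to $\frac12t^\gamma I$ under $\tilde\P_n$. Take the limit in \eqref{rosen}, for $M$ not an atom of this law. Since $\P_n(Y>M)\le C/M$, letting $M\to\infty$ gives $Z_n\to Z(t)$.

\subsection{Lattice animals}

Suppose $d\le4$. On $\mA\setminus\{Q=0\}$ some vertex collides with one of its ancestors. By \eqref{heat} this has probability at most $CnV^{-1}\sum_{j\le n}j^{-d/2}$, which tends to $0$. So the limit is the same as for trees.

Suppose $d\ge5$. Call a collision between $u$ and $v$ \emph{allowed} if, for one naming of the pair, $v$ is a leaf, $u$ is an ancestor of $v$, and the first step of the path from $u$ to $v$ strictly precedes $\phi(\bar v)-\phi(u)$ in our ordering of steps.

By \eqref{Delta}, with high probability the paths joining colliding pairs are short and pairwise disjoint. On this event, $\mA$ holds if and only if every collision is allowed. Indeed, no site is then used three times, so every collision in an unfolding is between a recorded leaf and its ancestor; the order condition holds because the search took the first unused bond. Conversely, if all collisions are allowed, then the image of $\mT$ is an animal with disjoint cycles. The search enters each cycle at $\phi(u)$ and goes round it in the prescribed direction, and so it reproduces $\mT$.

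The indicator that the endpoints of $P$ have a collision which is not allowed is at most $\chi_P$. Given $\mT$, it depends only on the steps along $P$. So \eqref{CS} applies to these indicators, with $e^{-\Lambda}$ replaced by $e^{-(\Lambda-\Lambda')}$, where $\Lambda'$ is the conditional mean number of allowed collisions along short paths.

Reversing a closed walk exchanges the two steps being compared. So a leaf has an allowed collision with its ancestor $j\ge2$ generations back with probability $\frac12\big(D^{*j}(o)-V^{-1}D^{*(j-2)}(o)\big)$. This is zero for $j=2$. The proportion of leaves tends to $1/e$ in probability, and any fixed number of generations contains $o(n)$ vertices. By \eqref{heat} it follows that
\[
\Lambda'\to\frac t{2e}\sum_{j\ge3}U^{*j}(o)\quad\text{in probability}.
\]
Hence $Z_n\to e^{-b_{\rm A}t}$, and Theorem~\ref{thm:cross} is proved.\qed

\section{The lower bound on the critical point}\label{sec:lower}

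We cut a polymer into pieces of size about $n_0$ and ignore the interaction between them. The cutting rule is chosen so that the total weight of the possible pieces is $O(1/n_0)$. This compensates for the order $n_0$ sites at which a piece can be attached.

\begin{LEM}\label{lem:cut}
Let $n_0\ge2$ and $x>0$ with $\lambda+x\le1$. Put $w_n=e^{(\lambda+x)n}Z_n$. Let $\mathcal N_k$ be the set of $(n_1,\dots,n_k)$ with $1\le n_i<n_0$ and $\sum_in_i\ge n_0-1$. There is an absolute constant $C_*$ such that $\lambda\le\lambda_c$ whenever
\begin{equation}\label{criterion}
\frac{C_*}{n_0}\sum_{k\ge1}\frac{k^4}{k!}\max_{\mathcal N_k}\prod_{i=1}^kw_{n_i}\le x.
\end{equation}
\end{LEM}

\begin{proof}
We first show that
\begin{equation}\label{conv}
\sum_{\mathcal N_k}\prod_ip_{n_i}\le C_*k^4/n_0.
\end{equation}
There are $k$ choices for the index of a largest $n_i$. Its value is at least $(n_0-1)/k$, so $p_{n_i}\le C(k/n_0)^{3/2}$. If the other entries sum to $s$, it can take at most $(s+1)\wedge n_0$ values. When those entries are independent with law $(p_n)$, the mean of $(s+1)\wedge n_0$ is at most $Ck\sqrt{n_0}$. This proves \eqref{conv}. By \eqref{un} and \eqref{criterion},
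\begin{equation}\label{Phi}
\Phi(x):=z\sum_{k\ge1}\frac1{k!}\sum_{\mathcal N_k}e^{x(1+\sum_in_i)}\prod_iu_{n_i}\le x.
\end{equation}

Consider the unfolding of a polymer $G\ni o$. Working from the leaves to the root, define the \emph{residual tree} of $v$ to consist of $v$ and the residual trees of its uncut children. Declare $v$ to be \emph{cut} if its residual tree has at least $n_0$ vertices.

For a cut vertex $v$ other than the root, its \emph{limb} is the set of bonds of $G$ which correspond to the edge $\bar vv$ or to an edge between descendants of $v$. The limb is attached at $\phi(\bar v)$. Its \emph{depth} is the largest number of cut vertices on a line of descent starting from $v$. Let $F_r$ be the total weight of the bond sets which occur, after translation, as limbs of depth at most $r$ attached at $o$. Thus $F_0=0$.

A limb of depth at most $r+1$ is a disjoint union of the following bond sets.
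\begin{enumerate}
\item Its first bond. The choices have total weight $z$.
\item A set of $k$ branches at $\phi(v)$, one for each uncut child of $v$. The $i$th is a bond followed by the image of a residual tree with $n_i$ vertices, which is a polymer with $n_i-1$ bonds. The choices for this branch have total weight at most $u_{n_i}$. The sizes lie in $\mathcal N_k$, since $v$ is cut and these children are not.
\item At each of at most $1+\sum_in_i$ sites, a set of limbs of depth at most $r$. The choices have total weight at most $e^{F_r}$ per site.
\end{enumerate}
Hence $F_{r+1}\le\Phi(F_r)$. Since $\Phi$ is increasing, \eqref{Phi} gives $F_r\le x$ for all $r$.

The residual tree of the root either has fewer than $n_0$ vertices or is described as in item 2. Therefore
\[
\sum_nu_n\le\sum_{n<n_0}u_ne^{xn}+\Phi(x)<\infty,
\]
and so $\lambda\le\lambda_c$.
\end{proof}

\begin{PRP}\label{prop:lower}
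$\liminf_{L\to\infty}N\lambda_c$ is strictly positive, and is at least $a$.
\end{PRP}

\begin{proof}
Take $n_0=\lceil KN\rceil$, with $K$ a large constant.

First let $\lambda=x=1/(2KN)$. Then $w_n\le eZ_n\le e$ for $n<n_0$. Every element of $\mathcal N_k$ has an entry of size at least $(n_0-1)/k$. By Theorem~\ref{thm:cross} and dominated convergence, $N$ times the left side of \eqref{criterion} has upper limit at most
\[
\frac{C_*}K\sum_{k\ge1}\frac{k^4e^k}{k!}Z(K/k).
\]
Since $Z(t)\to0$ as $t\to\infty$, this is less than $1/(2K)$ for large $K$. So $\liminf N\lambda_c\ge1/(2K)>0$.

Next let $a'<a$ and $\delta>0$. There is $B<\infty$ with $Z(t)\le Be^{-a't}$ for all $t\ge0$. Take $\lambda=(a'-2\delta)/N$ and $x=\delta/N$. For fixed $K$ and large $L$, Theorem~\ref{thm:cross} gives $w_n\le2Be^{-\delta n/N}$ for all $n<n_0$. The left side of \eqref{criterion} is then at most $C_Be^{-\delta K}/(KN)$, where $C_B$ does not depend on $K$. This is at most $\delta/N$ if $K$ is large. So $\liminf N\lambda_c\ge a'-2\delta$.
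\end{proof}

\section{The upper bound on the critical point}\label{sec:upper}

We build large polymers as chains of blocks of size about $tN$. The blocks lie in disjoint slabs and are joined near their extreme points by short connectors.

Fix a large integer $t$. Let $A$ and $h$ be the powers of two with
\[
t^2/2<A\le t^2,\qquad t^{-8}\sqrt N/2<h\le t^{-8}\sqrt N,
\]
and put
\[
H=t^2\sqrt N,\qquad \ell=A^2h\le t^{-4}\sqrt N,\qquad r=\sigma\sqrt\ell=A\sigma\sqrt h.
\]
Throughout this section $L$ is large depending on $t$. The constants $c,C$ do not depend on $t$. For a polymer $G$ define
\[
\Gamma_G(x)=\sum_{y\in G}\sum_{k=1}^{2\ell}kD^{*k}(y-x),
\]
where $y$ runs over the sites of $G$.

\subsection{Connectors}

A \emph{random connector} consists of an $\ell$-step random walk with step law $D$, called the spine, together with an independent copy of $(\mT,\phi)$ rooted at each of the $\ell-1$ interior vertices of the spine. We call these copies bushes.

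\begin{LEM}\label{lem:conn}
There are $c_0,C_0>0$, depending only on $d$, such that the following holds for large $t$. Let $G\ni x$ and $G'\ni x'$ be polymers with $\Gamma_G(x),\Gamma_{G'}(x')\le c_0/6$. Start a random connector at $x$, and translate $G'$ so that $x'$ is at the other end of the spine. Then with probability at least $c_0/2$:
\begin{itemize}
\item[(i)] the first coordinate increases by more than $6r$ along the spine, and the whole connector lies within distance $C_0r$ of $x$;
\item[(ii)] the connector has no collisions, and none of its vertices, other than the ends of the spine, lies in $G$ or in the translate of $G'$.
\end{itemize}
\end{LEM}

\begin{proof}
By Donsker's theorem, with probability at least some $c_1>0$ the spine gains more than $6r$ in the first coordinate and stays within $8r$ of $x$. By \eqref{surv}, all bushes have height less than $\ell$ with probability at least $e^{-2}$.

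Apply Lemma~\ref{lem:mod} with $h$ and $H$ both equal to $\ell$, so that all anchors are the root. The probability that some bush moves more than $ur$ from its root within $\ell$ generations is at most $Ce^{-cu^2}$. Choose $u$ to make this at most $e^{-2}/2$. With $C_0=8+u$ and $c_0=c_1e^{-2}/2$, it follows that with probability at least $c_0$, (i) holds and all bushes have height less than $\ell$.

It remains to bound the probability that (ii) fails for the connector with its bushes truncated at generation $\ell$. Apart from the ends of the spine, the expected number of its vertices at tree distance $k$ from a given end is at most $k$, and is zero for $k>2\ell$. So the expected number of these vertices lying in $G$ is at most $\Gamma_G(x)$. By reversal of the spine, the same holds for $G'$ with $\Gamma_{G'}(x')$.

Now count pairs at tree distance $k$, where $1\le k\le3\ell$. In a Poisson$(1)$ tree, the expected number of ordered pairs whose last common ancestor is in a given generation, and which lie given numbers of generations below it, is one. So pairs in the same bush contribute at most $C\ell^2k$ on average. Pairs in different bushes, or involving an end of the spine, contribute at most $C\ell k^2\le C\ell^2k$. By \eqref{heat} and \eqref{scale}, the expected number of collisions is at most
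\[
C\ell^2V^{-1}\sum_{k\le3\ell}k^{1-d/2}\le Ct^{-8},
\]
which is less than $c_0/6$ for large $t$.
\end{proof}

\subsection{Blocks}

Let $C_1=2C_0+4$. For a polymer $G$, let $\min G$ and $\max G$ be the least and greatest first coordinates of its sites. A \emph{block} is a triple $(G,x^-,x^+)$, considered up to translation, where $G$ is a polymer with at most $(t+1)N$ bonds, $x^\pm$ are sites of $G$, and
\begin{gather*}
\max G-\min G\ge C_1r,\qquad x^-_1\le\min G+3r,\qquad x^+_1\ge\max G-3r,\\
\Gamma_G(x^-)\le c_0/6,\qquad\Gamma_G(x^+)\le c_0/6.
\end{gather*}
Its \emph{length} is the graph distance from $x^-$ to $x^+$ in $G$. Its weight is $z$ times the weight of $G$.

\begin{LEM}\label{lem:block}
For large $t$, and all $\lambda\ge0$, there is $j$ such that the blocks of length $j$ have total weight
\[
W\ge t^{-C}e^{\lambda tN}Z(t+1).
\]
\end{LEM}

\begin{proof}
Let $E=\{tN\le|\mT|\le(t+1)N\}$. Then $\P(E)\le CN^{-1/2}$, and by Theorem~\ref{thm:cross},
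\begin{equation}\label{EA}
\P(E\cap\mA)\ge c\,t^{-3/2}N^{-1/2}Z(t+1).
\end{equation}
Let $G$ denote the image of $\mT$. We remove five events from $E\cap\mA$. In (a)--(d), $n\in[tN,(t+1)N]$.

(a) \emph{The height of $\mT$ is outside $[\sqrt N/t,H]$.} By \cite[Theorems 1.1 and 1.2]{ADJ}, the height of $\mT$ and the size of its largest generation each exceed $y\sqrt n$ with $\P_n$-probability at most $Ce^{-cy^2}$. A height below $\sqrt N/t$ forces a generation of size at least $\frac12t^{3/2}\sqrt n$. So (a) has $\P_n$-probability at most $Ce^{-ct^3}$.

(b) \emph{The height is at least $\sqrt N/t$, but $\max G-\min G<C_1r$.} Choose a longest ancestral path, using only $\mT$. Its image is a random walk which contains $t^3$ disjoint stretches of $\ell$ steps. By the central limit theorem, each stretch changes the first coordinate by more than $C_1r$ with probability at least $c$. So (b) has $\P_n$-probability at most $e^{-ct^3}$.

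(c) \emph{$Q>h^2/(4A)$.} Since $h^2/A$ is of order $N$ for fixed $t$, this has $\P_n$-probability $o(1)$ as $L\to\infty$, by \eqref{EQ}.

(d) \emph{More than $h^2/(4A)$ sites $x$ of $G$ have $\Gamma_G(x)>c_0/6$.} If $d\le3$ this is impossible for large $t$, since by \eqref{heat}
\[
\Gamma_G(x)\le CnV^{-1}\ell^{2-d/2}\le Ct\,(t^{-4})^{1/2}.
\]
If $d\ge4$, then \eqref{heat}, \eqref{pairs} and $(j+1)k\le(j+k)^2$ give
\[
\E_n\sum_{x\in G}\Gamma_G(x)\le CnV^{-1}\sum_{j\ge0}e^{-j^2/2n}\sum_{k\le2\ell}(j+k)^{2-d/2}=o(N).
\]
Here the double sum is $O(N)$ and $n/V\to0$ when $d=4$, while it is $o(N)$ and $n/V$ is bounded when $d\ge5$. So (d) has $\P_n$-probability $o(1)$.

(e) \emph{The exceptional event of Proposition~\ref{prop:mass}.} It has $\P$-probability at most $Ct^{18}N^{-1/2}e^{-ct^2}$.

By \eqref{jensen}, for large $t$ and then large $L$, these events remove at most half of the lower bound \eqref{EA}.

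On what remains, apply Proposition~\ref{prop:mass} to a vertex with maximal first coordinate. At least $h^2/A$ vertices lie within $3r$ of it. Since (c) and (d) fail, they occupy at least $h^2/(2A)$ distinct sites which can serve as $x^+$. The same holds for $x^-$. So $G$ gives at least $(h^2/2A)^2\ge t^{-C}N^2$ blocks, each of length at most $2H$.

As in \eqref{un}, for a polymer $G\ni o$ with $n-1$ bonds, $z$ times its weight equals $e^{\lambda n}$ times the probability of its unfolding. At most $(t+1)N$ translates of $G$ contain $o$. So the blocks of length at most $2H$ have total weight at least
\[
\frac{t^{-C}N^2}{(t+1)N}\,e^{\lambda tN}\cdot c\,t^{-3/2}N^{-1/2}Z(t+1).
\]
Dividing by the number of possible lengths, which is at most $3t^2\sqrt N$, gives the result.
\end{proof}

\subsection{Proof of Theorem \ref{thm:crit}}

Let $\lambda\ge0$, and take $j$ and $W$ from Lemma~\ref{lem:block}. Choose $k$ blocks $(G_i,x_i^-,x_i^+)$ of length $j$, and place the first with $x_1^-=o$. For each $i<k$, start a connector at $x_i^+$ and place the next block with $x_{i+1}^-$ at its other end. We require each connector to satisfy (i) and (ii) of Lemma~\ref{lem:conn}. These requirements involve only the shapes of the two adjacent blocks.

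The union is a polymer. Indeed, (i) gives $\min G_{i+1}>\max G_i$, so the blocks are disjoint. The first coordinate of $x_i^+$ exceeds $\min G_i$ by at least $(C_1-3)r>2C_0r$. It therefore exceeds $\max G_{i-1}$, and the first coordinate of $x_{i-1}^+$, by more than $2C_0r$. Since the $i$th connector lies within $C_0r$ of $x_i^+$, it meets no other connector and no block other than $G_i$ and $G_{i+1}$. By (ii) it meets these two only at the ends of its spine.

The union, with the site $x_k^+$ marked, determines the blocks and connectors. Every spine bond separates $o$ from $x_k^+$. So any geodesic between these sites consists alternately of $j$ bonds in a block and the $\ell$ bonds of a spine. This identifies the spines, and deleting their bonds leaves the blocks and bushes.

A collision-free connector whose bushes have $m$ vertices in total has $m+1$ bonds and probability $e^{-m}V^{-m-1}$. Its weight is $ze^{\lambda m}$ times this probability. By Lemma~\ref{lem:conn}, the permitted connectors between two given blocks therefore have total weight at least $zc_0/2$. It follows that, for every $k$,
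\[
\sum_nn\,g_n(z/V)^{n-1}\ge z^{-1}W^k(c_0/2)^{k-1}.
\]
If $W>2/c_0$, the left side is infinite and so $\lambda\ge\lambda_c$. By Lemma~\ref{lem:block}, for every large integer $t$,
\[
\limsup_{L\to\infty}N\lambda_c\le\frac{C\log t-\log Z(t+1)}t.
\]
Since $Z$ is monotone, the lower limit of the right side as $t\to\infty$ is $a$. Together with Proposition~\ref{prop:lower}, this gives
\[
a\le\liminf N\lambda_c\le\limsup N\lambda_c\le a,
\]
where the lower limit is positive and the upper limit is finite. This proves \eqref{goal}. Finally $ez_c-1\sim\lambda_c$, and $N\sim(L/\sqrt3)^{4d/(8-d)}$ for $d\le3$.\qed

\section{The constant in two dimensions}\label{sec:airy}

We now prove Theorem~\ref{thm:airy}. Let $T$ be a uniform tree on $\{1,\dots,n\}$. Embed it in $\R^2$ at points $X_1=0,X_2,\dots,X_n$, using independent steps with density $\psi(y)=\pi^{-1}e^{-|y|^2}$. Each coordinate of a step has variance $1/2$. We claim that
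\begin{equation}\label{dimred}
\E\prod_{\{i,j\}\notin T}\big(1-\vep e^{-|X_i-X_j|^2}\big)=n^{2-n}\sum_{G}(-\vep)^{|G|-n+1},
\end{equation}
where the sum is over connected graphs on $\{1,\dots,n\}$ and $|G|$ is the number of edges. This is a special case of \cite{BI03}, and it has a short direct proof. Expanding the product turns the left side into
\[
n^{2-n}\sum_T\sum_{G\supset T}(-\vep)^{|G|-n+1}\,\pi^{1-n}\int\exp\Big(-\sum_{\{i,j\}\in G}|x_i-x_j|^2\Big)dx_2\cdots dx_n.
\]
In two dimensions the integral equals $\pi^{n-1}$ divided by the determinant of the reduced Laplacian of $G$. By the matrix-tree theorem, that determinant is the number of $T\subset G$. This proves \eqref{dimred}.

Put $\vep=sn^{-3/2}$, with $s>0$ fixed. A graph search assigns to each tree $T$ a set of $\mathfrak a(T)$ permitted edges, in such a way that every connected graph arises exactly once as a tree together with a subset of its permitted edges. For uniform $T$, the variable $n^{-3/2}\mathfrak a(T)$ converges in law to $\mB$ (\cite{Spencer}, \cite{ABG}). So the right side of \eqref{dimred} equals $\E(1-\vep)^{\mathfrak a(T)}$ and tends to $\E e^{-s\mB}$.

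For the left side, consider
\[
Y'=n^{-3/2}\sum_{i,j}\psi(X_i-X_j)=\frac{n^{-3/2}}{(2\pi)^2}\int\hat\psi(k)\Big|\sum_je^{\mathrm ik\cdot X_j}\Big|^2dk,\qquad\hat\psi(k)=e^{-|k|^2/4}.
\]
Here $s_n=2^{-1/2}n^{1/4}$. As in \eqref{L2}, the squared sum has mean at most $n(1-\hat\psi(k))^{-2}$. So the region $|k|>K/s_n$ contributes at most $CK^{-2}+o(1)$ to $\E Y'$. The region $|k|\le K/s_n$ contributes $2I_K(\mu_n)+o(1)$ to $Y'$. Hence $Y'$ converges in law to $2I$.

The diagonal terms and the edges of $T$ contribute $O(n^{-1/2})$ to $Y'$. So the product in \eqref{dimred} equals $\exp\big(-(1+o(1))s\pi Y'/2+o(1)\big)$. Taking limits, we obtain $\E e^{-s\pi I}=\E e^{-s\mB}$ for all $s>0$. Thus $\pi I$ and $\mB$ have the same law.

The Laplace transform of the excursion area is (see \cite{Janson})
\[
\E e^{-s\mB}=\sqrt{2\pi}\,s\sum_{j\ge1}\exp\big(-2^{-1/3}\alpha_js^{2/3}\big).
\]
With $s=t^{3/2}/(2\pi)$ this gives
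\[
Z(t)=\frac{t^{3/2}}{\sqrt{2\pi}}\sum_{j\ge1}\exp\Big(-\frac{\alpha_j\,t}{2\pi^{2/3}}\Big).
\]
Therefore $a_2=\alpha_1/(2\pi^{2/3})$, and the last assertion of Theorem~\ref{thm:airy} follows from Theorem~\ref{thm:crit}.\qed

\end{document}
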